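# Stability of Riemann solutions of arbitrary amplitude for the barotropic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the viscous counterpart of every Riemann solution without vacuum is asymptotically stable for the one-dimensional barotropic Navier–Stokes equations. The waves may have any strength. The data are small $H^1$ perturbations of the separated waves, with no zero-mass or localization condition. In particular, the superposition of a strong viscous shock and a strong rarefaction is stable; previous results on this pattern require a weak shock. The theorem extends to planar waves in two and three dimensions when the transverse period is at most a small multiple of the shock width.

## 1. Introduction

Let $d\in\{1,2,3\}$ and $\Omega=\mathbb R\times(\mathbb R/\ell\mathbb Z)^{d-1}$, with points $(x,y)$. We study solutions $\mathbf U=(\rho,\mathbf u)$ of

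$$
\rho_t+\operatorname{div}(\rho\mathbf u)=0,\qquad
\rho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla P(\rho)=\mathcal L\mathbf u:=\mu\Delta\mathbf u+(\mu+\lambda)\nabla\operatorname{div}\mathbf u. \tag{1.1}
$$

Here $\mu>0$ and $\mu+\lambda\ge0$ are constants, and we set $\nu=2\mu+\lambda$. The pressure is smooth, with $P'>0$ and $P''\ge0$. This includes $P=\rho^\gamma$ for all $\gamma\ge1$. We write
$$v=1/\rho,\qquad p(v)=P(1/v),\qquad c(v)=\sqrt{-p'(v)},$$
and note that $p''>0$.

### 1.1 Previous results

The large-time behavior of (1.1) is expected to follow the inviscid Riemann solution, with each shock replaced by its viscous profile.

*Waves of one type.* In one dimension, rarefactions of any strength are stable by Matsumura–Nishihara [17, 18], who also began the study of viscous shocks [16]. Mascia–Zumbrun [13] reduced the stability of a strong shock to a spectral condition. Following Vasseur–Yao [20], He–Huang [5] proved stability of a single shock of any strength, and Chang [4] treated two separated strong shocks. These shock results require perturbations that are integrable or have square-integrable antiderivatives.

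*A shock and a rarefaction.* The antiderivative method is not compatible with the energy method for rarefactions. The stability of the composite pattern was raised in 1986 in [17] and remained open for decades; see [14]. Kang–Vasseur–Wang [11] proved it for weak waves, using the method of $a$-contraction with shifts [10]. Shi–Wang [19] extended this to $\mathbb R\times\mathbb T^2$, after Wang–Wang [21] had treated a single weak planar shock.

In 2026, Huang–Kang–Lee–Oh [7] allowed a large rarefaction in an inflow problem, and Zhang–Zhao [22] allowed large perturbations of a shock. In all of these works the shock is weak. Blochas–Cheng [2] showed that viscous $a$-contraction can fail for large shocks. For strong planar shocks in several dimensions, numerical evidence of stability is given in [8].

### 1.2 The result

Fix a Riemann solution with states $W_-,W_m,W_+\in(0,\infty)\times\mathbb R$, written in the variables $W=(v,u)$. Wave 1 joins $W_-$ to $W_m$, and wave 2 joins $W_m$ to $W_+$. An absent wave counts as a constant rarefaction. Let $\mathcal S\subset\{1,2\}$ index the shocks. Let $\delta$ be the largest jump of $v$ across a shock, with $\delta=0$ if $\mathcal S=\emptyset$.

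*Shocks.* For $j\in\mathcal S$, the Rankine–Hugoniot conditions say that both end states satisfy
$$u+\sigma_jv=s_j,\qquad \sigma_ju-p(v)=b_j.$$
Here $s_j$ is the shock speed and $\sigma_j,b_j$ are constants. The Lax conditions are
$$c(v_-)<-\sigma_1<c(v_m)\quad(j=1),\qquad c(v_+)<\sigma_2<c(v_m)\quad(j=2). \tag{1.2}$$
The viscous profile $S_j=(v_j^S,u_j^S)$ solves
$$u_j^S+\sigma_jv_j^S=s_j,\qquad \sigma_j\nu\,(v_j^S)'=g_j(v_j^S),\qquad g_j(v):=\sigma_j(s_j-\sigma_jv)-p(v)-b_j. \tag{1.3}$$
We normalize $v_j^S(0)$ to be the mean of its end values. Given a position $X_j(t)$, put $W_j(t,x)=S_j(x-X_j(t))$.

*Rarefactions.* For $j\notin\mathcal S$ we use the smooth rarefaction of [17, 12]. Let $\xi_l\le\xi_r$ be the edge speeds of the fan, and let $\xi$ solve
$$\xi_t+\xi\xi_x=0,\qquad \xi(0,x)=\xi_0(x)=\tfrac12(\xi_r+\xi_l)+\tfrac12(\xi_r-\xi_l)\tanh x.$$
Then $W_j(t,x)$ is the point of the rarefaction curve at which $u+(-1)^jvc(v)=\xi(t,x)$. It converges uniformly to the centered fan as $t\to\infty$.

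*The composite wave* is
$$\bar W=(\bar v,\bar u)=W_1+W_2-W_m,\qquad \bar\rho=1/\bar v,\qquad \bar{\mathbf U}^X=(\bar\rho,\bar u\,\mathbf e_1).$$
We write $\bar{\mathbf U}^0$ when $X_j=s_jt$. Let $n=1$ if $d=1$, and $n=4$ if $d=2,3$.

**Theorem.** *Let $\mathcal K\subset(0,\infty)\times\mathbb R$ be any compact rectangle. There is $\kappa_0=\kappa_0(P,\mu,\lambda,\mathcal K)>0$ with the following property. Take any Riemann solution with states in $\mathcal K$, and assume that*
$$d=1,\qquad\text{or}\qquad d\in\{2,3\}\ \text{ and }\ \delta\ell\le\kappa_0 .$$
*Then there are $T_0,\varepsilon_0,C,\kappa>0$ such that, whenever $T\ge T_0$ and*
$$E_0:=\|\mathbf U_0-\bar{\mathbf U}^0(T)\|_{H^n(\Omega)}\le\varepsilon_0,$$
*system (1.1) has a unique strong solution on $[T,\infty)$ with $\mathbf U(T)=\mathbf U_0$. There are $C^1$ functions $X_j$, $j\in\mathcal S$, such that*
$$\sup_{t\ge T}\|\mathbf U-\bar{\mathbf U}^X\|_{L^2}+\sum_{j\in\mathcal S}\|\dot X_j-s_j\|_{L^2(T,\infty)}\le C(E_0+T^{-1/6}), \tag{1.4}$$
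$$\lim_{t\to\infty}\Big(\|\mathbf U-\bar{\mathbf U}^X\|_{L^\infty}+\sum_{j\in\mathcal S}|\dot X_j-s_j|\Big)=0. \tag{1.5}$$
*If $d=1$, the first norm in (1.4) may be replaced by the $H^1$ norm. If $d\ge2$, then $\|\nabla_y\mathbf U(t)\|_{L^2}\le CE_0e^{-\kappa(t-T)}$.*

**What is new.** For $d=1$, the theorem removes every restriction on the wave strengths from the shock–rarefaction problem. It also gives stability of one or two strong shocks under perturbations that are merely in $H^1$. For $d=2,3$, it covers waves of any strength when the period is small, with no spectral hypothesis. For an arbitrary period, it covers a weak shock together with a rarefaction of any strength.

**Scope.** The condition $T\ge T_0$ means that initially the waves have separated and the rarefactions have spread out. The threshold $\varepsilon_0$ is independent of $T$. We do not treat large perturbations, such as those produced by initially overlapping strong waves. We also do not treat strong shocks with a large transverse period.

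### 1.3 Method

We start from the cancellation that Li and Wang [12, Lemma 4.2] used for planar rarefactions. Since
$$\mathcal L\mathbf u=\nu\nabla\operatorname{div}\mathbf u+\mu(\Delta-\nabla\operatorname{div})\mathbf u \tag{1.6}$$
and the last term is divergence free, the viscous term cancels against the gradient of the continuity equation. In one dimension this gives the effective velocity of Kanel' [9] and Bresch–Desjardins [3].

We use the cancellation to obtain an exact nonlinear system for two *flux variables*, which vanish on every translate of the shock. Their energy is dissipated wherever the flow is compressive. This is a local, nonlinear counterpart of the antiderivative estimate in [5, 20]. Flux variables also appear in linear Evans function computations [1].

The main step is to glue this energy, used near each shock, to the relative entropy, used elsewhere. The Lax inequalities give the gluing terms a good sign. The use of a weight and a shift follows Kang–Vasseur [10]. In several dimensions, two further applications of (1.6) reduce the problem to the planar one.

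**Notation.** $\|\cdot\|$ is the spatial $L^2$ norm. The letters $C$ and $\kappa$ denote large and small positive constants. Unless stated otherwise, they depend only on the equations, $\ell$, and the Riemann solution. Sums over $j$ run over $\mathcal S$. We put $z_j=x-X_j(t)$ and $Y_j=X_j-s_jt$.

## 2. The composite wave

The function $g_j$ is strictly concave and has simple zeros at the two end volumes. Between them, $0<g_j\le C_{\mathcal K}\delta^2$, where $C_{\mathcal K}$ denotes a constant depending only on $P,\mu,\lambda,\mathcal K$. Hence (1.3) gives, for some $\alpha>0$,
$$(u_j^S)'<0,\qquad |S_j^{(k)}(z)|\le C_ke^{-2\alpha|z|}\ \ (k\ge1),\qquad |S_j'|+|S_j''|\le C_{\mathcal K}\delta^2. \tag{2.1}$$

For a rarefaction, $\xi_x=\xi_0'/(1+t\xi_0')$ along characteristics. This function is unimodal in $x$ and lies in $[0,1/t]$. Since $|\xi_0^{(k)}|\le C_k\xi_0'$, we also have $|\partial_x^k\xi|\le C_k\xi_x$. So the velocity component of $W_j$ is nondecreasing in $x$, and
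$$t\|\partial_x^kW_j\|_{L^\infty}+\|\partial_x^kW_j\|_{L^1}\le C_k\ \ (k\ge1),\qquad \|\partial_x^2W_j\|_{L^1}\le C/t. \tag{2.2}$$

From now on $\varepsilon>0$ is small, and we assume
$$t\ge T\ge1/\varepsilon,\qquad |Y_j(t)|\le\varepsilon t. \tag{2.3}$$
All speeds of wave 1 are less than $u_m$, and all speeds of wave 2 exceed $u_m$. Let $I_1=(-\infty,u_mt]$ and $I_2=[u_mt,\infty)$. The exponential tails of $S_j$ and $\tanh$ give
$$|\partial_x^k(\bar W-W_j)|\le C_ke^{-\kappa(t+|x-u_mt|)}\quad\text{on }I_j,\qquad j=1,2,\quad k\ge0. \tag{2.4}$$

Define the residuals
$$r_1=\bar v_t+\bar u\bar v_x-\bar v\bar u_x,\qquad r_2=\bar u_t+\bar u\bar u_x+\bar v\,p(\bar v)_x-\nu\bar v\bar u_{xx}.$$
A shock alone has residual $-\dot Y_jS_j'$. A rarefaction $(v,u)$ alone has residual $(0,-\nu vu_{xx})$. The interaction terms are controlled by (2.4). Thus there is $f\ge0$ with $\|f\|_{L^1}+\|f\|_{L^2}\le C/t$ such that
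$$
\begin{aligned}
&|r_1|+|r_{1,x}|+|r_2|\le C\sum_j|\dot Y_j|e^{-2\alpha|z_j|}+f,
&&\bar u_x\ge-C\sum_je^{-2\alpha|z_j|},\\
&|\bar W_x|\le C\sum_je^{-2\alpha|z_j|}+C/t,
&&|\bar W_{xx}|\le C\sum_je^{-2\alpha|z_j|}+f.
\end{aligned} \tag{2.5}
$$

## 3. Two identities for planar flows

In Sections 3 and 4 we consider the one-dimensional system with a force:
$$\varrho Dv=u_x,\qquad \varrho Du+p(v)_x=\nu u_{xx}+F,\qquad \varrho=1/v,\quad D=\partial_t+u\partial_x. \tag{3.1}$$
Write $w=(\phi,\psi)=(v-\bar v,u-\bar u)$. Locally in time we assume $w\in C_tH^1$, $\psi\in L^2_tH^2$ and $F\in L^2_tL^2$. We also assume
$$\|w(t)\|_{H^1}\le\varepsilon. \tag{3.2}$$

Differentiating $Dv=vu_x$ gives $\varrho D(v_x)=u_{xx}$. The viscous term therefore cancels in the equation for $h=u-\nu v_x$:
$$\varrho Dh+p(v)_x=F. \tag{3.3}$$
The identities below hold in distributions. The chain rule for $D$ is justified by Friedrichs' commutator lemma, because $u_x\in L^2_tL^\infty$ and $D(v_x)\in L^2_tL^2$.

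### 3.1 Flux variables

For $j\in\mathcal S$ define
$$A_j=u+\sigma_jv-s_j,\qquad B_j=\sigma_jh-p(v)-b_j,\qquad \Phi_j=\frac12\Big(A_j^2+\frac{B_j^2}{c(v)^2}\Big).$$
We drop the index $j$ when discussing a single shock.

**Lemma 1.** *With $c=c(v)$,*
$$\varrho D\Phi-\big(A(B+\nu A_x)\big)_x+\nu A_x^2-\frac{p''(v)}{2c^4}\,u_xB^2=F\Big(A+\frac{\sigma B}{c^2}\Big). \tag{3.4}$$
*Moreover,*
$$\sigma\nu v_x=g(v)+\sigma A-B. \tag{3.5}$$

*Proof.* We have $B+\nu A_x=\sigma u+\nu u_x-p(v)-b$. So (3.1) and (3.3) give
$$\varrho DA=(B+\nu A_x)_x+F,\qquad \varrho DB=\sigma(c^2v_x+F)+c^2u_x=c^2A_x+\sigma F.$$
Multiply these by $A$ and $B/c^2$, add, and use $\varrho D(c^{-2})=p''c^{-4}u_x$. This proves (3.4). Identity (3.5) follows from the definitions. ∎

Put $\pi=p(v)-p(\bar v)$. By (1.3), $A$ and $B$ vanish on the profile. Hence (2.4) gives, on $I_j$,
$$(A,\ A_x,\ B)=(\psi+\sigma\phi,\ \ \psi_x+\sigma\phi_x,\ \ \sigma\psi-\pi-\sigma\nu\phi_x)+O(e^{-\kappa t}). \tag{3.6}$$

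### 3.2 The shifts

Fix $0\le\zeta\in C_c^\infty(-1,1)$ with $\int\zeta=1$. We determine $X_j(t)$ by
$$\int\zeta(z)\Big(\varrho(t,X_j+z)-\frac1{v_j^S(z)}\Big)dz=0. \tag{3.7}$$
Under (2.3) and (3.2), the derivative of the left side with respect to $X_j$ is $\int\zeta\,(1/v_j^S)'+O(\varepsilon)$. This is bounded away from zero. The implicit function theorem therefore continues $X_j$ as a $C^1$ function while these assumptions hold.

The continuity equation can be written as $\varrho_t+s\varrho_x+(\varrho A)_x=0$. Differentiating (3.7) then gives $\dot Y\int\zeta\varrho_x=-\int\zeta'\varrho A$. Thus
$$|\dot Y_j|\le C\sup_{|z_j|\le1}|A_j|\le C\big(\|w\|_{L^\infty}+e^{-\kappa t}\big)\le C\varepsilon. \tag{3.8}$$

### 3.3 Relative entropy

We average the relative entropies associated with $u$ and $h$. Set
$$\omega=\psi-\nu\phi_x,\qquad Q=\int_{\bar v}^v\big(p(\bar v)-p(v')\big)dv',\qquad \eta=Q+\tfrac14(\psi^2+\omega^2).$$
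Then $\eta$ is comparable to $|w|^2+\phi_x^2$. Also set
$$\mathcal Q=\varrho\psi^2+P(\varrho)-P(\bar\rho)-P'(\bar\rho)(\varrho-\bar\rho).$$
Since $P$ is convex, $0\le\mathcal Q\le C|w|^2$.

**Lemma 2.** *We have*
$$\varrho D\eta+\Big(\pi\psi-\frac\nu2\psi\psi_x\Big)_x+\frac\nu2\big(\psi_x^2+c(v)^2\phi_x^2\big)=-\bar u_x\mathcal Q+\mathcal R, \tag{3.9}$$
*where*
$$|\mathcal R|\le C|\bar W_x||w||w_x|+C(|w|+|w_x|)\big(|\bar W_{xx}||w|+|r_1|+|r_{1,x}|+|r_2|+|F|\big).$$

*Proof.* Subtract the equations for $\bar W$ from (3.1), and differentiate the first resulting equation. This gives
$$D\phi=v\psi_x+G_1,\qquad D\psi=-v\pi_x+\nu v\psi_{xx}+G_2,\qquad D(\phi_x)=v\psi_{xx}+G_3, \tag{3.10}$$
where
$$
\begin{aligned}
G_1&=\phi\bar u_x-\psi\bar v_x-r_1,\\
G_2&=-\phi\,p(\bar v)_x-\psi\bar u_x+\nu\phi\bar u_{xx}+vF-r_2,\\
G_3&=\phi\bar u_{xx}-\psi\bar v_{xx}-r_{1,x}.
\end{aligned}
$$
In particular, $D\omega=-v\pi_x+G_2-\nu G_3$. With $\pi_2=\pi-p'(\bar v)\phi$, we also have
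$$DQ=-\pi D\phi-\pi_2D\bar v,\qquad D\bar v=\bar v\bar u_x+\psi\bar v_x+r_1.$$
Therefore
$$D\eta=v\Big[-(\pi\psi)_x+\frac\nu2\psi\psi_{xx}+\frac\nu2\phi_x\pi_x\Big]+\big[-\pi G_1-\pi_2D\bar v+\psi G_2\big]-\frac\nu2(\phi_xG_2+\omega G_3).$$
In the second bracket the terms containing $\psi\bar v_x$ cancel. That bracket equals
$$-\bar u_x(\psi^2+\pi\phi+\bar v\pi_2)+p'(\bar v)\phi r_1+\psi(\nu\phi\bar u_{xx}+vF-r_2).$$
Since $P'(\bar\rho)(\varrho-\bar\rho)=\bar vp'(\bar v)\phi/v$, we have $\psi^2+\pi\phi+\bar v\pi_2=v\mathcal Q$. Finally,
$$\pi_x=-c(v)^2\phi_x+(p'(v)-p'(\bar v))\bar v_x.$$
Multiplying by $\varrho$ gives (3.9) and the stated bound. ∎

## 4. The planar estimate

**Proposition 3.** *For every Riemann solution as in Section 1.2 there are $\varepsilon_1,C>0$ with the following property. Suppose that (2.3), (3.1), (3.2) and (3.7) hold on $[T,T_*)$, with $\varepsilon\le\varepsilon_1$. Then*
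$$\sup_{[T,T_*)}\|w\|_{H^1}^2+\int_T^{T_*}\Big(\|w_x\|^2+\sum_j\dot Y_j^2\Big)dt\le C\Big(\|w(T)\|_{H^1}^2+T^{-1/3}+\|F\|^2_{L^1_tL^2}+\|F\|^2_{L^2_tL^2}\Big).$$
*If $T_*=\infty$ and the right side is finite, then $\|w\|_{L^\infty}\to0$ and $\dot Y_j\to0$.*

*Proof.* We use parameters $\beta\in(0,\alpha]$, $L\ge1$ and $\theta\in(0,1)$. They will be chosen in this order, and $\varepsilon_1$ will be chosen last. In this proof $C$ and $\kappa$ do not depend on these parameters. The constant $C_L$ may depend on $L$, and $C_*,\kappa_*$ may depend on $\beta,L,\theta$.

**Step 1. The functional.** Fix $K>1$ such that $K>(1+|\sigma_j|/c(v_{\rm up}))^2$ for each shock. Here the upstream volume $v_{\rm up}$ is $v_-$ for $j=1$ and $v_+$ for $j=2$. Let $k_j(z)=1$ on the side of $z=0$ that faces the middle state, and $k_j(z)=K$ on the other side. Define
$$\chi_j(z)=\max\Big\{0,\ 1-\frac{\theta}{k_j(z)}\big(e^{\beta(|z|-L)_+}-1\big)\Big\}.$$
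This Lipschitz function equals $1$ on $[-L,L]$ and is monotone on each side. It is supported in $[-\Lambda,\Lambda]$, where
$$\Lambda=L+\beta^{-1}\log(1+K/\theta).$$
We always evaluate $\chi_j$, $k_j$ and $S_j$ at $z_j$. For small $\varepsilon$, (2.3) places the set $\{|z_j|\le\Lambda\}$ in the interior of $I_j$.

Define a weight $a(t,x)$ by
$$a=\theta+k_j(1-\chi_j)\ \text{ on }I_j\ \text{ if }j\in\mathcal S,\qquad a=\theta+1\ \text{ on }I_j\ \text{ if }j\notin\mathcal S.$$
It is Lipschitz and equals $\theta+1$ near $x=u_mt$. Where $\chi_j>0$, it equals $\theta e^{\beta(|z_j|-L)_+}$. Consequently, on all of $\mathbb R$,
$$\theta\le a\le K+\theta,\qquad a_x=-\sum_jk_j\chi_j',\qquad |\chi_j'|\le\beta a,\qquad a\le\theta e^{\alpha|z_j|}. \tag{4.1}$$

Our functional is
$$\mathcal E=\int\varrho\Big(a\eta+\sum_j\chi_j\Phi_j\Big)dx.$$
We have $D\chi_j=(u-\dot X_j)\chi_j'$ and $Da=-\sum_jk_jD\chi_j$. Lemmas 1 and 2 therefore give
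$$
\begin{aligned}
\dot{\mathcal E}&+\frac\nu2\int a(\psi_x^2+c^2\phi_x^2)+\sum_j\int\chi_j\Big(\nu A_{j,x}^2-\frac{p''}{2c^4}u_xB_j^2\Big)\\
&=\sum_j\int\chi_j'J_j+\int a(\mathcal R-\bar u_x\mathcal Q)+\sum_j\int\chi_jF\Big(A_j+\frac{\sigma_jB_j}{c^2}\Big),
\end{aligned} \tag{4.2}
$$
where
$$J=\varrho(u-\dot X)(\Phi-k\eta)-A(B+\nu A_x)-k\Big(\pi\psi-\frac\nu2\psi\psi_x\Big).$$

**Step 2. The gluing terms are dissipative.** We claim that, for large $L$ and small $\varepsilon$,
$$\chi_j'J_j\le|\chi_j'|\big(-\kappa|w|^2+C|w_x|^2+Ce^{-\kappa t}\big). \tag{4.3}$$
By the reflection $(x,u)\mapsto(-x,-u)$, it suffices to treat $j=2$.

Consider one of the two intervals on which $\chi'\ne0$. There, $v$ and $\bar v$ are within $O(\varepsilon+e^{-\alpha L})$ of the corresponding end volume $v_e\in\{v_m,v_+\}$. Put $c_e=c(v_e)$ and $M=\sigma/c_e$. By (3.6) and (3.8),
$$\varrho(u-\dot X)=-\sigma+\varrho(A-\dot Y)=-\sigma+O(\varepsilon).$$
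It follows that
$$J=J^0+O\big((\varepsilon+e^{-\alpha L})|w|^2+|w||w_x|+|w_x|^2+e^{-\kappa t}\big),$$
where, with $A^0=\psi+\sigma\phi$ and $B^0=\sigma\psi+c_e^2\phi$,
$$J^0=-\frac\sigma2\Big((A^0)^2+\frac{(B^0)^2}{c_e^2}\Big)-A^0B^0+k\Big(\frac\sigma2(\psi^2+c_e^2\phi^2)+c_e^2\phi\psi\Big).$$
Since $A^0\pm B^0/c_e=(1\pm M)(\psi\pm c_e\phi)$, this form diagonalizes:
$$J^0=\frac{c_e}4\Big[(1-M)\big((1-M)^2-k\big)(\psi-c_e\phi)^2-(1+M)\big((1+M)^2-k\big)(\psi+c_e\phi)^2\Big].$$
Now apply the Lax conditions (1.2).

- On the left, $\chi'>0$, $k=1$ and $0<M<1$. Both coefficients are negative.
- On the right, $\chi'<0$, $M>1$ and $k=K>(1+M)^2$. Both coefficients are positive.

In both cases $\chi'J^0\le-\kappa|\chi'||w|^2$. Young's inequality gives (4.3).

**Step 3. The remainders.** Set
$$\mathcal I=\sum_j\Big(\dot Y_j^2+\int e^{-\alpha|z_j|}(|w|^2+|w_x|^2)\,dx\Big).$$
By (4.1), $ae^{-2\alpha|z_j|}\le\theta e^{-\alpha|z_j|}$. Hence (2.5) and Lemma 2 give
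$$\int a(\mathcal R-\bar u_x\mathcal Q)\le C\theta\mathcal I+Ct^{-1}\|w_x\|^{1/2}+C\|F\|\|w\|_{H^1}. \tag{4.4}$$
For the middle term we used $\|w\|_{H^1}\le1$ and
$$\int\big(t^{-1}|w||w_x|+f(|w|+|w_x|)\big)\le Ct^{-1}(\|w\|_{L^\infty}+\|w_x\|)\le Ct^{-1}\|w_x\|^{1/2}.$$

**Step 4. The flux variables control the shock layer.** Set
$$\mathcal G=\sum_j\int\Big(\chi_jA_{j,x}^2+\chi_j|(u_j^S)'|B_j^2+|\chi_j'||w|^2\Big)dx.$$
We claim that
$$\mathcal I\le C_L\Lambda\,\mathcal G+Ce^{-\alpha L}\|w_x\|^2+C_Le^{-\kappa t}. \tag{4.5}$$

Fix a shock and use $z$ as the coordinate. The integral of $|\chi'|$ over $\{z\ge L:\chi\ge\frac12\}$ is $\frac12$. So this interval contains a point $z_*$ with $|w(z_*)|^2\le2\mathcal G$. We have $\chi\ge\frac12$ on $[-L,z_*]$, an interval of length at most $2\Lambda$. Integrating $A_x$ from $z_*$ and using (3.6), we get
$$\sup_{|z|\le L}A^2\le C\Lambda\mathcal G+Ce^{-\kappa t}.$$
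By (3.8), the same bound holds for $\dot Y^2$. Since $(u^S)'<0$ everywhere, we also have
$$\int_{-L}^L(A_x^2+B^2)\,dz\le C_L\mathcal G.$$

Let $\varphi=v-v^S$. By (3.7), $\varphi$ vanishes somewhere in $[-1,1]$. By (1.3) and (3.5),
$$\sigma\nu\varphi_x=g(v)-g(v^S)+\sigma A-B.$$
Gronwall's inequality gives $\|\varphi\|_{H^1(-L,L)}\le C_L\|(A,B)\|_{L^2(-L,L)}$. Since $u-u^S=A-\sigma\varphi$, we conclude from (2.4) that
$$\|w\|^2_{H^1(-L,L)}\le C_L\Lambda\mathcal G+C_Le^{-\kappa t}.$$
For $\pm z>L$ we have
$$|w(z)|^2\le2|w(\pm L)|^2+2(|z|-L)\|w_x\|^2.$$
Integrating against $e^{-\alpha|z|}$ completes the proof of (4.5).

**Step 5. Choice of parameters.** On the support of $\chi_j$ we have $u_x=(u_j^S)'+\psi_x+O(\varepsilon)$. Thus (4.1)–(4.4) give
$$\dot{\mathcal E}+\kappa\int a|w_x|^2+\kappa\mathcal G\le C\beta\int a|w_x|^2+C\theta\mathcal I+C\mathcal N, \tag{4.6}$$
where
$$\mathcal N=(\|\psi_x\|_{L^\infty}+\varepsilon)\sum_j\int\chi_jB_j^2+t^{-1}\|w_x\|^{1/2}+\|F\|\big(\|w\|_{H^1}+\mathcal E^{1/2}\big)+e^{-\kappa t}.$$
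Insert (4.5) into (4.6), and choose the parameters as follows.

1. Choose $\beta$ with $C\beta\le\kappa/2$. Since $a\ge\theta$, this leaves $\frac\kappa2\theta\|w_x\|^2$ on the left.
2. Choose $L$ so large that Step 2 applies and $Ce^{-\alpha L}\le\kappa/4$. This absorbs $C\theta e^{-\alpha L}\|w_x\|^2$ for every $\theta$.
3. Choose $\theta$ so small that $CC_L\theta\Lambda\le\kappa/2$. This is possible because $\Lambda$ grows only logarithmically as $\theta\to0$.

Using (4.5) once more, we obtain
$$\dot{\mathcal E}+\kappa_*\big(\|w_x\|^2+\mathcal G+\mathcal I\big)\le C_*\mathcal N. \tag{4.7}$$

**Step 6. Conclusion.** Multiply the second equation of (3.10) by $-\psi_{xx}$ and use (2.5):
$$\frac d{dt}\|\psi_x\|^2+\kappa\|\psi_{xx}\|^2\le C\big(\|w_x\|^2+\mathcal I+t^{-2}+\|F\|^2\big). \tag{4.8}$$
Let $\mathcal E_1=\mathcal E+\tau\|\psi_x\|^2$, with $\tau>0$ so small that $C\tau\le\kappa_*/2$. Then
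$$\kappa_*\|w\|_{H^1}^2\le\mathcal E_1\le C_*\big(\|w\|_{H^1}^2+e^{-\kappa t}\big).$$

The function $|(u_j^S)'|$ is bounded below on $[-\Lambda,\Lambda]$, so $\int\chi_jB_j^2\le C_*\mathcal G$. By (3.6), we also have $\int\chi_jB_j^2\le C_*\varepsilon^2$. The first term of $\mathcal N$ is therefore at most
$$C_*\varepsilon\big(\|\psi_x\|_{H^1}\mathcal G^{1/2}+\mathcal G\big),$$
and it is absorbed when $\varepsilon$ is small. Apply Young's inequality to the second term of $\mathcal N$. Then (4.7) and (4.8) give
$$\dot{\mathcal E}_1+\kappa_*\big(\|w_x\|^2+\|\psi_{xx}\|^2+\mathcal I\big)\le C_*\big(t^{-4/3}+\|F\|^2+\|F\|\mathcal E_1^{1/2}\big). \tag{4.9}$$
Integrating in time proves the estimate.

Now let $T_*=\infty$. The function $\int(\varrho\phi_x^2+\psi_x^2)dx$ is integrable in time. Its derivative is bounded above by an integrable function: this follows from (3.10), (4.8), (4.9) and $\|G_3\|^2\le C(\mathcal I+t^{-2})$. Hence it tends to zero. Therefore $\|w\|_{L^\infty}^2\le2\|w\|\|w_x\|\to0$, and (3.8) gives $\dot Y_j\to0$. ∎

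## 5. Two estimates in several dimensions

Let $d\in\{2,3\}$. Write
$$\mathbf w=\mathbf U-\bar{\mathbf U}^X,\qquad q=\log\rho,\qquad \mathbf D=\partial_t+\mathbf u\cdot\nabla.$$
Then (1.1) becomes
$$\mathbf Dq+\operatorname{div}\mathbf u=0,\qquad \mathbf D\mathbf u+P'(\rho)\nabla q=\rho^{-1}\mathcal L\mathbf u. \tag{5.1}$$
We consider solutions with $\mathbf w\in C_tH^4$ whose velocity component lies locally in $L^2_tH^5$. We assume (2.3) and
$$\|\mathbf w(t)\|_{H^3}+\|\mathbf w(t)\|_{W^{2,\infty}}\le\varepsilon. \tag{5.2}$$

The first estimate combines the Li–Wang cancellation with a weight that makes strong compression harmless. Weights play a similar role in [13].

**Lemma 4.** *If $\varepsilon$ is small and $\|\mathbf w(T)\|_{H^4}\le1$, then $\|\mathbf w(t)\|_{H^4}\le C$, with $C$ independent of $\varepsilon$, $T$ and $t$.*

*Proof.* By (2.1), (2.2) and (5.2), $(q,\mathbf u)$ is bounded in $W^{2,\infty}$ and its gradient is bounded in $H^2$. Put $Z=\|\nabla^5\mathbf u\|$. Interpolation gives $\|\nabla^4\mathbf u\|^2\le CZ$. Below, $\mathbf R$ denotes any term with $\|\mathbf R\|^2\le C(1+Z)$.

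For a multi-index $\gamma$ with $|\gamma|=3$, let $\mathbf V_\gamma=\partial^\gamma\mathbf u$. Apply $\nabla\partial^\gamma$ and $\partial^\gamma$ to the two equations in (5.1). Leibniz' rule gives
$$\mathbf D\nabla\partial^\gamma q+\nabla\operatorname{div}\mathbf V_\gamma=O(|\nabla\mathbf u||\nabla^4q|)+\mathbf R,$$
$$\rho\,\mathbf D\mathbf V_\gamma+\rho P'\nabla\partial^\gamma q=\mathcal L\mathbf V_\gamma+\mathbf R. \tag{5.3}$$
Set $\mathbf H_\gamma=\nu\nabla\partial^\gamma q+\rho\mathbf V_\gamma$ and $|\mathbf H|^2=\sum_\gamma|\mathbf H_\gamma|^2$. By (1.6),
$$\mathbf D\mathbf H_\gamma+\frac{\rho P'}\nu\mathbf H_\gamma=\mathbf C_\gamma+O(|\nabla\mathbf u||\mathbf H|)+\mathbf R,\qquad \mathbf C_\gamma=\mu(\Delta-\nabla\operatorname{div})\mathbf V_\gamma.$$
The constant in the $O$-term depends only on $d$.

Let $\mathcal H=\int\rho^{-N}|\mathbf H|^2$, with $N$ to be chosen. Since $\operatorname{div}\mathbf C_\gamma=0$,
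$$\int\rho^{-N}\mathbf H_\gamma\cdot\mathbf C_\gamma=\int\big(\rho^{1-N}\mathbf V_\gamma-\nu\,\partial^\gamma q\,\nabla\rho^{-N}\big)\cdot\mathbf C_\gamma\le CZ.$$
Using $\mathbf D\rho^{-N}=N\rho^{-N}\operatorname{div}\mathbf u$, we obtain
$$\dot{\mathcal H}+\int\rho^{-N}\Big(\frac{2\rho P'}\nu-(N+1)\operatorname{div}\mathbf u-C_d|\nabla\mathbf u|\Big)|\mathbf H|^2\le CZ+C\mathcal H^{1/2}(1+Z)^{1/2},$$
where $C_d$ depends only on $d$. Choose $N+1=C_d$. We have
$$\nabla\mathbf u=\sum_j(u_j^S)'\,\mathbf e_1\otimes\mathbf e_1+O(\varepsilon),\qquad (u_j^S)'<0,$$
so $\operatorname{div}\mathbf u+|\nabla\mathbf u|\le C\varepsilon$. For small $\varepsilon$ it follows that
$$\dot{\mathcal H}+\kappa\mathcal H\le C(1+Z).$$

Next let $\mathcal V=\sum_\gamma\big(\mu\|\nabla\mathbf V_\gamma\|^2+(\mu+\lambda)\|\operatorname{div}\mathbf V_\gamma\|^2\big)$. This is comparable to $\|\nabla^4\mathbf u\|^2$, so $\mathcal V\le CZ$. Test (5.3) with $-\rho^{-1}\mathcal L\mathbf V_\gamma$. Ellipticity of $\mathcal L$ gives
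$$\dot{\mathcal V}+\kappa Z^2\le C(1+\mathcal H).$$
For a small $\tau>0$, the last two differential inequalities yield
$$\frac d{dt}(\mathcal H+\tau\mathcal V)+\kappa(\mathcal H+\tau\mathcal V)\le C.$$
This bounds $\nabla^4(q,\mathbf u)$ in $L^2$. Together with (2.1), (2.2) and (5.2), it proves the lemma. ∎

The second estimate uses the same cancellation after applying $\Delta^{-1}\operatorname{div}$, as in the theory of the effective viscous flux [6].

**Lemma 5.** *There is $\kappa_0=\kappa_0(P,\mu,\lambda,\mathcal K)>0$ such that, if $\delta\ell\le\kappa_0$ and $\varepsilon$ is small, then*
$$\|\nabla_y\mathbf U(t)\|\le Ce^{-\kappa(t-T)}\|\nabla_y\mathbf U(T)\|.$$

*Proof.* Within this proof, $C$ and $\kappa$ depend only on $P,\mu,\lambda,\mathcal K$. Let
$$\Gamma=\sup\big(|\nabla q|+|\nabla\mathbf u|+|\mathbf D\mathbf u|\big).$$
By (2.1), (2.2), (5.1) and (5.2), we have $\Gamma\le C\delta^2+C'\varepsilon$, where $C'$ may depend on the waves. For small $\varepsilon$, therefore,
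$$\Gamma\le C,\qquad \Gamma\ell^2\le C\kappa_0^2,\qquad \Gamma\ell\le C\kappa_0. \tag{5.4}$$

Let the subscript $y$ denote one transverse derivative. Differentiating the equations gives
$$\rho\,\mathbf Dq_y=-\operatorname{div}(\rho\mathbf u_y),\qquad \rho\,\mathbf D\mathbf u_y+\nabla(\rho P'q_y)=\mathcal L\mathbf u_y+\mathbf f, \tag{5.5}$$
where $\mathbf f=-\rho q_y\mathbf D\mathbf u-\rho\,\mathbf u_y\cdot\nabla\mathbf u$. Thus $|\mathbf f|\le C\Gamma(|q_y|+|\mathbf u_y|)$.

Let $E_1=\frac12\int\rho(|\mathbf u_y|^2+P'q_y^2)$. Test (5.5) with $P'q_y$ and $\mathbf u_y$, and use Poincaré's inequality $\|\mathbf u_y\|\le\ell\|\nabla\mathbf u_y\|$. This gives
$$\dot E_1+\mu\ell^{-2}\|\mathbf u_y\|^2\le C\Gamma\big(\|q_y\|^2+\|\mathbf u_y\|^2\big). \tag{5.6}$$

Let $\langle\cdot\rangle$ denote the average in $y$, and let $\Pi=\mathrm{Id}-\langle\cdot\rangle$. Functions in the range of $\Pi$ have only frequencies of size at least $1/\ell$. Hence $\Theta=\Delta^{-1}\operatorname{div}\Pi(\rho\mathbf u_y)$ satisfies
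$$\|\Theta\|\le C\ell\|\mathbf u_y\|,\qquad \|\nabla\Theta\|\le C\|\mathbf u_y\|.$$
Apply $\Delta^{-1}\operatorname{div}\Pi$ to the second equation of (5.5). Both $\mathbf u_y$ and $\rho P'q_y=P(\rho)_y$ have zero average, so
$$\Theta_t+\rho P'q_y-\nu\operatorname{div}\mathbf u_y=\Delta^{-1}\operatorname{div}\Pi\big(\mathbf f-\operatorname{div}(\rho\,\mathbf u\otimes\mathbf u_y)\big).$$
Add $\nu$ times the equation $\mathbf Dq_y+\operatorname{div}\mathbf u_y=-\mathbf u_y\cdot\nabla q$. The divergences cancel, and (5.4) gives
$$\|\mathbf D(\nu q_y+\Theta)+\rho P'q_y\|\le C\|\mathbf u_y\|+C\kappa_0\|q_y\|.$$

Now let $E_2=\int\rho\big(\frac\nu2q_y^2+q_y\Theta\big)$. For small $\kappa_0$,
$$\dot E_2=\int\rho q_y\,\mathbf D(\nu q_y+\Theta)+\int\rho\,\mathbf u_y\cdot\nabla\Theta\le-\kappa\|q_y\|^2+C\|\mathbf u_y\|^2.$$
Also $E_2\ge-C\ell^2\|\mathbf u_y\|^2$. Choose a small $\tau=\tau(P,\mu,\lambda,\mathcal K)>0$ and set $E=E_1+\tau\ell^{-2}E_2$. Then $E\ge E_1/2$. By (5.4) and (5.6),
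$$\dot E+(\kappa-C\kappa_0^2)\,\ell^{-2}\big(\|q_y\|^2+\|\mathbf u_y\|^2\big)\le0.$$
Take $\kappa_0$ so small that $C\kappa_0^2\le\kappa/2$. For fixed $\ell$, $E$ is comparable to $\|q_y\|^2+\|\mathbf u_y\|^2$, so it decays exponentially. ∎

## 6. Proof of the theorem

We use the standard local existence theory; see [18] for $d=1$ and the iteration in [15] for $d\ge2$. Suppose the data differ by an $H^n$ function from a smooth bounded background whose derivatives lie in $L^2$, and the density is bounded below. Then there is a unique local solution. Its perturbation lies in $C_tH^n$, and its velocity perturbation lies in $L^2_tH^{n+1}$. The existence time depends only on the $H^n$ norm, the lower bound for the density, and bounds for the background.

Let $\varrho=\rho$ if $d=1$, and $\varrho=\langle\rho\rangle$ otherwise. At $t=T$ and $X_j=s_jT$, the left side of (3.7) is $O(E_0+e^{-\kappa T})$. By the nondegeneracy in Section 3.2, (3.7) has a solution with
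$$|Y_j(T)|+\|\mathbf U_0-\bar{\mathbf U}^X(T)\|_{H^n}\le C(E_0+e^{-\kappa T}).$$

Fix a small $\varepsilon$, and then take $E_0$ and $1/T$ much smaller. Let $[T,T_*)$ be the maximal interval on which the solution and the shifts exist and satisfy (2.3), together with (3.2) if $d=1$ or (5.2) if $d\ge2$.

**The case $d=1$.** Proposition 3 with $F=0$ gives (1.4) on $[T,T_*)$, with the $H^1$ norm. By Cauchy–Schwarz,
$$|Y_j(t)|\le C(E_0+T^{-1/6})\sqrt t. \tag{6.1}$$
Thus the assumed bounds on $w$ and $Y_j$ hold with $\varepsilon/2$ in place of $\varepsilon$. Local existence and Section 3.2 then force $T_*=\infty$. Proposition 3 also gives (1.5).

**The case $d=2,3$.** Define the mean velocity and the fluctuation by
$$\hat{\mathbf u}=(u,u^\perp)=\langle\rho\mathbf u\rangle/\varrho,\qquad \tilde{\mathbf U}=(\tilde\rho,\tilde{\mathbf u})=(\rho-\varrho,\ \mathbf u-\hat{\mathbf u}).$$
We have $\tilde\rho=\Pi\rho$ and $\tilde{\mathbf u}=\Pi\mathbf u-\langle\rho\,\Pi\mathbf u\rangle/\varrho$. Lemma 4 gives $\|\tilde{\mathbf U}\|_{H^4}\le C$. Poincaré's inequality, Lemma 5 and interpolation then give
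$$\|\tilde{\mathbf U}\|+\|\tilde{\mathbf U}\|_{H^2}^2\le CE_0e^{-\kappa(t-T)}. \tag{6.2}$$

Average the conservative form of (1.1) in $y$, using $\langle\rho\tilde{\mathbf u}\rangle=0$. We find that $(1/\varrho,u)$ solves (3.1) and that
$$\varrho Du^\perp=\mu u^\perp_{xx}+F^\perp. \tag{6.3}$$
The force $\mathbf F=(F,F^\perp)$ is
$$\mathbf F=-\partial_x\big\langle\rho(\tilde{\mathbf u}\cdot\mathbf e_1)\tilde{\mathbf u}\big\rangle-\partial_x\big\langle P(\rho)-P(\varrho)-P'(\varrho)\tilde\rho\big\rangle\mathbf e_1-\mathcal L\big(\langle\tilde\rho\,\tilde{\mathbf u}\rangle/\varrho\big).$$
Each term is at least quadratic in $\tilde{\mathbf U}$ and contains at most two derivatives. Since $H^2(\Omega)$ is an algebra,
$$\|\mathbf F\|\le C\|\tilde{\mathbf U}\|_{H^2}^2\le CE_0e^{-\kappa(t-T)}.$$

By (5.2), the planar perturbation $w=(1/\varrho-\bar v,\ u-\bar u)$ satisfies $\|w\|_{H^1}\le C\varepsilon$. Proposition 3, applied with $C\varepsilon$ in place of $\varepsilon$, gives
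$$\sup_t\|w\|_{H^1}+\sum_j\|\dot Y_j\|_{L^2_t}\le C(E_0+T^{-1/6}).$$
Testing (6.3) with $u^\perp$ and with $-u^\perp_{xx}/\varrho$ gives
$$\sup_t\|u^\perp\|^2+\int\|u_x^\perp\|^2dt\le CE_0^2,\qquad \frac d{dt}\|u_x^\perp\|^2\le C\big(\|u_x^\perp\|^2+\|\mathbf F\|^2\big). \tag{6.4}$$
Together with (6.2), these bounds prove (1.4), and hence (6.1), on $[T,T_*)$.

By Sobolev embedding, interpolation and Lemma 4,
$$\|\mathbf w\|_{H^3}+\|\mathbf w\|_{W^{2,\infty}}\le C\|\mathbf w\|_{H^{15/4}}\le C\|\mathbf w\|^{1/16}\|\mathbf w\|_{H^4}^{15/16}\le C(E_0+T^{-1/6})^{1/16}.$$
For small $\varepsilon_0$ and large $T_0$, this is at most $\varepsilon/2$, and $|Y_j|\le\varepsilon t/2$. Since the $H^4$ norm stays bounded, local existence and Section 3.2 again force $T_*=\infty$.

Finally, Proposition 3 gives $\|w\|_{L^\infty}\to0$ and $\dot Y_j\to0$. By (6.4), $\|u_x^\perp\|\to0$, and hence $\|u^\perp\|_{L^\infty}\to0$. By (6.2), $\|\tilde{\mathbf U}\|_{L^\infty}\to0$. This proves (1.5). The decay of $\nabla_y\mathbf U$ is Lemma 5. ∎
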